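\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tO}{\tilde O}

\title{Space- and Time-Efficient Maintenance of Dense Subgraphs\\ on Dynamic Streams Against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharya, Henzinger, Nanongkai and Tsourakakis (STOC 2015) showed how to track the maximum subgraph density of an $n$-node graph, under edge insertions and deletions, with $\tO(n)$ space and $\tO(1)$ update time at once. Their approximation ratio is $4+\eps$, their time bound is amortized, and the updates must be chosen by an oblivious adversary. Later algorithms achieve the ratio $1+\eps$, but they either store the whole graph or keep the assumption on the adversary.

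We remove all three restrictions together. Our one-pass algorithm maintains a $(1+\eps)$-approximate densest subgraph, and an estimate of its density, in $\eps^{-3}n\poly\log(n/\eps)$ bits with $\poly(\log n,1/\eps)$ \emph{worst-case} update time. It is correct with high probability throughout a stream of polynomial length chosen by an \emph{adaptive} adversary, who sees the subgraph after every update. For constant $\eps$ the space is optimal up to a polylogarithmic factor. If the query time is unrestricted, the space drops to $\eps^{-2}n\poly\log(n/\eps)$ bits.
\end{abstract}

\section{Introduction}

A graph that is very large and changes all the time makes two demands on an algorithm: it must work in far less memory than the graph occupies, and it must react to each change quickly. A third demand appears when the answers influence the graph. A moderator who is shown a dense cluster of spam accounts will remove its links, and from then on the updates depend on the random choices of the algorithm.

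Graph sketches meet the first demand, and deterministic dynamic algorithms meet the other two. For the densest subgraph problem, Bhattacharya, Henzinger, Nanongkai and Tsourakakis~\cite{BHNT} met the first two simultaneously. We show that all three can be met, with an approximation ratio arbitrarily close to one.

\subsection{Problem definition}

Let $G=(V,E)$ be an undirected, unweighted graph with $n$ nodes and $m$ edges. For $S\subseteq V$, let $e_G(S)$ count the edges with both endpoints in $S$. The \emph{density} of a nonempty set $S$ is $\rho_G(S)=e_G(S)/|S|$, and $\rho^*(G)=\max_S\rho_G(S)$.

\paragraph{The model.} The graph is initially empty. The algorithm knows $n$ and a bound $T$ on the number of updates. It sees each update once and supports these operations.
\begin{itemize}
\item \textsc{Insert}$(u,v)$ adds an absent edge, and \textsc{Delete}$(u,v)$ removes a present edge.
\item \textsc{QueryValue} returns an estimate of $\rho^*(G)$.
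\item \textsc{QuerySubgraph} lists a set of nodes whose density is close to $\rho^*(G)$.
\end{itemize}
We write $G^{(t)}$ for the graph after $t$ updates and $\textsc{Opt}^{(t)}=\rho^*(G^{(t)})$. Time is measured on a RAM with words of $\Theta(\log(nT/\eps))$ bits. The notation $\tO(\cdot)$ hides $\poly(\log(nT),1/\eps)$ factors.

\paragraph{The adversary.} An \emph{oblivious} adversary fixes the stream in advance. An \emph{adaptive} adversary chooses each update after seeing the answers to both queries at all earlier times. It has unlimited computational power, but it cannot inspect the memory of the algorithm.

\subsection{Our Results}

\begin{theorem}\label{th:main}
Fix a constant $c>0$ and let $\eps\in(0,1)$. There is a randomized algorithm that processes $T$ updates in $O(\eps^{-3}n\log^9(nT/\eps))$ bits of space, with $\tO(n)$ preprocessing time and $\tO(1)$ worst-case update time. It maintains a number $\textsc{Output}^{(t)}$ and a set $S^{(t)}\subseteq V$. Against every adaptive adversary, with probability at least $1-(nT)^{-c}$,
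\[
\frac{\textsc{Opt}^{(t)}}{1+\eps}\ \le\ \textsc{Output}^{(t)}\ \le\ \rho_{G^{(t)}}(S^{(t)})\ \le\ \textsc{Opt}^{(t)}\qquad\text{for all }t\le T.
\]
\textsc{QueryValue} takes $O(1)$ time and \textsc{QuerySubgraph} takes $O(|S^{(t)}|)$ time.
\end{theorem}

Compared with the main theorem of~\cite{BHNT}, the ratio improves from $4+\eps$ to $1+\eps$, the update time is worst-case, and the adversary is adaptive. Even for insertion-only streams and an oblivious adversary, a $2$-approximation needs $\Omega(n)$ bits~\cite[Lemma 7]{BKV}. So for constant $\eps$ and polynomial $T$, both resources are optimal up to polylogarithmic factors.

The oblivious sampling algorithm of~\cite{MTVV} has space proportional to $\eps^{-2}$ rather than $\eps^{-3}$. We can match this against an adaptive adversary, but only with slow queries.

\begin{theorem}\label{th:second}
The approximation guarantee and the update time of Theorem~\ref{th:main} can be achieved in $O(\eps^{-2}n\log^9(nT/\eps))$ bits, if a query may take $2^n\cdot\tO(n)$ time.
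\end{theorem}

\subsection{Previous work}

\begin{center}
\begin{tabular}{llllll}
\toprule
 & Ratio & Space & Update time & Value query & Adversary\\
\midrule
\cite{BHNT} & $4+\eps$ & $\tO(n)$ & $\tO(1)$ amortized & $O(1)$ & oblivious\\
\cite{MTVV,EHW} & $1+\eps$ & $\tO(n)$ & $\tO(1)$ & $\poly(n)$ & oblivious\\
\cite{SW,CCH} & $1+\eps$ & $\tO(m+n)$ & $\tO(1)$ worst-case & $O(1)$ & adaptive\\
Theorem~\ref{th:main} & $1+\eps$ & $\tO(n)$ & $\tO(1)$ worst-case & $O(1)$ & adaptive\\
\bottomrule
\end{tabular}
\end{center}

McGregor et al.~\cite{MTVV}, Esfandiari et al.~\cite{EHW} and Mitzenmacher et al.~\cite{MPPTX} proved that a uniform sample of $\tO(n)$ edges preserves the maximum density. Mitrovi\'c and Pan~\cite{MP} recently obtained a sparsification result for directed graphs. Sawlani and Wang~\cite{SW} gave a deterministic dynamic $(1+\eps)$-approximation, which Chekuri et al.~\cite{CCH} made faster. It is natural to run such an algorithm on a sample, as Bera et al.~\cite{BBCG} do to handle edge weights. The resulting guarantee holds only for an oblivious adversary, because the answers leak the sample.

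Adaptive adversaries are comparatively well understood on insertion-only streams~\cite{BJWY}, where sampling each arriving element with a fresh coin is robust~\cite{BY,BHM}. Deletions change the picture. For example, maintaining a spanning forest then takes $\Omega(n^2)$ bits, since the adversary can recover the graph by repeatedly deleting the edges it is shown~\cite{CGS}. Gribelyuk et al.~\cite{GLWYZ,GLL} recently gave space-efficient robust algorithms for frequency moments and certain norms under deletions. Bernstein et al.~\cite{BBP} maintain sparsifiers against an adaptive adversary by resampling the edges at a node, which requires storing those edges. We know of no earlier constant-factor approximation for densest subgraph with $\tO(n)$ space and $\tO(1)$ update and query times against an adaptive adversary.

\subsection{Overview of our techniques}

Suppose that the maximum density is about $d$, and that we sample edges with probability $p=\tO(1)/d$. The adversary can learn the sample and delete it at almost no cost to the density. Our sample therefore \emph{keeps} deleted edges for a while. It is a sample of the current edges together with some recently deleted ones, which we call \emph{ghosts}. Every edge has an owner among its endpoints, and a node resamples its edges before it has collected $\eps d$ ghosts. Resampling at a node is the idea of~\cite{BBP}. The difficulty here is that we cannot resample edges that we did not store.

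We therefore give each edge, when it is inserted, a tape containing all the coins it will ever use. An edge whose unread coins are all tails can never influence anything again, so it can be forgotten. This saves space only if the tapes have length $\tO(1)$, no matter how long an edge lives and how much changes around it. Two constructions ensure this.

First, the edges of an owner are kept in $\tO(1)$ tiers in the style of Bentley and Saxe~\cite{BS}. A tier is resampled only because of its own losses, so a rapid turnover of young edges does not use up the coins of old ones.

Second, we maintain an orientation in which every edge changes its owner only $\tO(1)$ times during its life. Each node has one bag of capacity $\Theta(d)$ on each of $\tO(1)$ levels. A new edge goes to the lowest level with room, and a bag that loses edges refills itself from higher levels, so edges only move down. The levels are analyzed by a halving argument like the one for the $(\alpha,d,L)$-decomposition of~\cite{BHNT}. Losses and refills are both measured by coins. We let the probability of these coins decrease slightly with the level. This keeps bags from draining, and it also confines each update to a single chain of refills, which gives the worst-case bound.

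When $m$ is much larger than $dn$, too many edges have heads on their tapes. The guess $d$ is useless at such times, so it need not contribute to the answers. It can therefore record the net change of the graph in a fresh linear sketch, about which the adversary learns nothing. Switching between sparse and dense intervals, and hashing edges into buckets to speed up a sketch, both come from~\cite{BHNT}.

\subsection{Roadmap}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:ideal} analyzes the sampling process with unlimited resources. Section~\ref{sec:impl} implements it in small space and time. Section~\ref{sec:wrap} proves Theorems~\ref{th:main} and~\ref{th:second}.

\section{Notations and Preliminaries}\label{sec:prelim}

We assume that $1/\eps$ is an integer and $\eps\le 1/10$, and we rescale $\eps$ at the end. Graphs may have parallel edges. Parallel edges of the input carry distinct \emph{names}, an update specifies a name, and the names are totally ordered. We write $[a]=\{1,\dots,a\}$.

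\subsection{Parameters}

Let $\ell=\lceil C\log_2(nT/\eps)\rceil$. Our union bounds range over nodes, names, updates, random numbers drawn, parts of the data structure, and hash buckets used during the run. Each of these counts is at most a fixed polynomial in $n$, $T$, $1/\eps$ and $\ell$. We take the constant $C$ so large that all of them are below $2^{\ell/2}$.

Let $\delta=\eps$ for Theorem~\ref{th:main} and $\delta=1/10$ for Theorem~\ref{th:second}. Define the integers
\[
s=\frac{80\ell^3}{\eps^2},\qquad k=\frac{\delta s}{4\ell^2},\qquad R=\frac{56\ell^2}{\delta},\qquad F=2\ell^2R.
\]
We will use that $k\ge20\ell$, $kR=14s$ and $20\ell^2\le s/400$.

A \emph{scale} is specified by a power of two $M\ge2\ell$. Its sampling rate is $p=2\ell/M$ and its guess for the density is the integer $d=s/p$.

\subsection{A concentration bound}

The following is a standard martingale form of the Chernoff bound.

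\begin{lemma}\label{lm:chernoff}
Let $\xi_1,\xi_2,\dots$ be a sequence of random bits of bounded length, each equal to $1$ with probability $q$ conditioned on the past. Let $I_j\in\{0,1\}$ be determined before $\xi_j$ is drawn. Put $N=\sum_jI_j$ and $Y=\sum_jI_j\xi_j$. For all $\gamma\in(0,1]$ and $z>0$,
\[
\Pr\bigl[\,|Y-qN|>\gamma qN+z/\gamma\,\bigr]\le2e^{-z}.
\]
\end{lemma}

\begin{proof}
For real $\lambda$, the conditional expectation of $e^{\lambda I_j\xi_j}$ is at most $\exp((e^\lambda-1)qI_j)$. Hence $\exp(\lambda Y-(e^\lambda-1)qN)$ has expectation at most $1$. If $|\lambda|\le1$ then $e^\lambda-1\le\lambda+\lambda^2$, and Markov's inequality gives $\Pr[\lambda(Y-qN)-\lambda^2qN>z]\le e^{-z}$. Take $\lambda=\pm\gamma$.
\end{proof}

\subsection{Two results on hashing and sparse recovery}

A random polynomial of degree less than $K$ over $\mathrm{GF}(2^{O(\ell)})$ gives a $K$-wise independent hash function whose range size is a power of two. It occupies $O(K)$ words and is evaluated in $\poly(K,\ell)$ time. The next lemma uses the truncated inclusion--exclusion argument familiar from~\cite{EGLNV}.

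\begin{lemma}\label{lm:tv}
Let $X_1,\dots,X_N$ be $K$-wise independent bits, each equal to $1$ with probability $p$, where $K\ge11pN$. Then $\Pr[\sum_iX_i\ge K]\le2^{-K}$, and $(X_1,\dots,X_N)$ is within total variation distance $2^{-K}$ of fully independent bits.
\end{lemma}

\begin{proof}
We may assume $N\ge K$. Let $\beta=\binom NKp^K\le(epN/K)^K\le4^{-K}$. Under both distributions, $\Pr[\sum_iX_i\ge K]\le\beta$.

Fix $A\subseteq[N]$ with $|A|=a<K$, and expand $\Pr[\{i:X_i=1\}=A]$ by inclusion--exclusion over the indices outside $A$. By the Bonferroni inequalities, this probability lies between the partial sums of orders $K-a-1$ and $K-a$. Each term of these sums involves at most $K$ bits, so the sums are the same for both distributions. The two sums differ by $\binom{N-a}{K-a}p^K$. Adding over all such $A$ gives $\beta\sum_{a<K}\binom Ka=(2^K-1)\beta$. So the distance is at most $\frac12(2^K+1)\beta\le2^{-K}$.
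\end{proof}

We also use syndrome decoding of ternary BCH codes.

\begin{lemma}[\cite{Ber68,Ber70}]\label{lm:recover}
For all $K$ and $U$ there is a deterministic linear sketch of vectors in $\mathrm{GF}(3)^U$ that occupies $O(K\log U)$ bits. Changing one coordinate takes $\poly(K,\log U)$ time. A vector with at most $K$ nonzero coordinates can be recovered from its sketch in $\poly(K,\log U)$ time and $O(K\log U)$ bits.
\end{lemma}

\subsection{Multigraphs of small density}

The next lemma is the orientation algorithm of Kopelowitz et al.~\cite{KKPS}, applied to densest subgraph as in~\cite{SW}. We include a proof because we need it for multigraphs.

\begin{lemma}\label{lm:orient}
Let $H$ be a dynamic multigraph on $V$, initially empty, with $\rho^*(H)\le D$ at all times. With $O(n+|E(H)|)$ words and $\poly(D,\ell/\eps)$ worst-case update time, one can deterministically maintain a number $\eta$ and a set $S$, stored as a prefix of an array, such that
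\[
\rho_H(S)\ \ge\ \eta\ \ge\ \frac{\rho^*(H)-\ell/\eps}{1+\eps}.
\]
\end{lemma}

\begin{proof}
We maintain an orientation whose out-degrees satisfy $o(u)\le o(v)+1$ for every arc $u\to v$. Let $\Delta=\max_vo(v)$, so that $\Delta\ge\rho^*(H)$. Put $Y_j=\{v:o(v)\ge\Delta-j\}$. Since $(1+\eps)^{\ell/\eps}\ge2^\ell>n$, some $j<\ell/\eps$ satisfies $|Y_{j+1}|\le(1+\eps)|Y_j|$. Every arc that starts in $Y_j$ ends in $Y_{j+1}$. Hence $S=Y_{j+1}$ has density at least $\eta=(\Delta-\ell/\eps)/(1+\eps)$. This also shows that $\Delta\le(1+\eps)D+\ell/\eps$.

In describing an update, $o$ denotes the out-degrees before it. A new edge is oriented $u\to v$ with $o(u)\le o(v)$. Starting at $u$, follow arcs along which $o$ drops by one for as long as possible, and reverse this path. After deleting an arc $u\to v$, start at $u$, walk backwards along arcs whose tail has $o$ larger by one for as long as possible, and reverse this path. In both cases only the last node of the walk changes its out-degree. The maximality of the walk implies that the invariant is restored.

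A walk has $O(\Delta+1)$ steps. Each node keeps a list of its out-arcs, and a search tree of its in-arcs keyed by the out-degree of the tail. One change of out-degree changes $O(\Delta+1)$ keys. Finally, we keep the nodes in an array sorted by out-degree, together with the block boundaries. One swap updates this array, and each $Y_j$ is a prefix of it.
\end{proof}

\section{A Sample That Survives Adaptive Deletions}\label{sec:ideal}

In this section we fix a scale and ignore time and space. Every insertion creates a new \emph{item}, which lives until that edge is deleted. Each item has a \emph{tape} of $F$ independent entries, uniform in $[M]$, which are read in order and at most once. For $0\le i\le\ell$, an entry is an \emph{$i$-head} if it is at most $2\ell-i$. This has probability $p_i=(2\ell-i)/M\ge p/2$. A \emph{head} is a $0$-head, and $p_0=p$.

A stream is \emph{admissible} if each update is determined by the entries read so far and by randomness that is independent of the tapes. We condition on that other randomness. Then, given the history, all unread entries are independent and uniform.

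The process below maintains two multigraphs $H^+$ and $H^-$ on $V$. We write
\[
\hat e(S)=e_{H^+}(S)/p,\qquad \tilde e(S)=\bigl(e_{H^+}(S)-e_{H^-}(S)\bigr)/p.
\]

\begin{theorem}\label{th:ideal}
On an admissible stream, with probability $1-O(2^{-\ell})$, the following hold after every update. We have $\rho^*(H^+)\le14s\ell$, and for every $S\subseteq V$,
\begin{equation}\label{eq:upper}
\hat e(S)\le(1+\eps)e_G(S)+2\delta d|S|,\qquad \tilde e(S)\le(1+\eps)e_G(S)+\eps d|S|.
\end{equation}
If moreover $\rho^*(G)\le d$, then for every $S\subseteq V$,
\begin{equation}\label{eq:lower}
\min\{\hat e(S),\tilde e(S)\}\ge(1-\eps)e_G(S)-\eps d|S|.
\end{equation}
\end{theorem}

The proof occupies the remainder of this section.

\subsection{The process}

\paragraph{Data structures.} Each node $v$ \emph{owns} a \emph{bag} $B(v,i)$ for every \emph{level} $i\in[\ell]$. A live item lies either in a bag owned by one of its endpoints, or in the \emph{pool}, which has level $\ell+1$. Each bag is divided into $\ell$ \emph{tiers}. A tier $\tau$ has a set $X_\tau$ of items, two multisets of edges $H_\tau^+$ and $H_\tau^-$, and a counter $r_\tau$. Initially all of these are empty or zero.

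The multigraphs $H^+$ and $H^-$ are the multiset unions of the $H^+_\tau$ and of the $H^-_\tau$. A bag is \emph{full} if $\sum_\tau|H^+_\tau|\ge4s$, where the sum is over its tiers.

\paragraph{Moving an item.} There are two basic operations.
\begin{itemize}
\item \textsc{Enter}$(e,\tau)$. Put $e$ in $X_\tau$ and read its next entry (an \emph{entering read}). If it is a head, add a copy of the edge to $H_\tau^+$.
\item \textsc{Leave}$(e)$. Read the next entry $x$ of $e$ (a \emph{leaving read}), and take $e$ out of its tier or the pool. If $e$ was in a tier $\tau$ and $x$ is a head, add a copy of the edge to $H_\tau^-$. If this makes $|H_\tau^-|=k$, then \emph{clear} $\tau$. Return $x$.
\end{itemize}
Note that a copy of $e$ in $H^+_\tau$ stays there until $\tau$ is cleared.

To clear $\tau$, empty $X_\tau$, $H^+_\tau$ and $H^-_\tau$, and increment $r_\tau$. If $R$ does not divide $r_\tau$, the items that were in $X_\tau$ enter $\tau$ again. Otherwise they are \emph{promoted}: they enter the next tier of the same bag. If an item is due to be promoted from tier $\ell$, the process \emph{halts}.

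\paragraph{Handling updates.} Figure~\ref{fig:process} gives the remaining procedures.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\textsc{Insert}$(e)$, where $e$ has endpoints $u<v$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Find the first bag that is not full among $B(u,1),B(v,1),B(u,2),B(v,2),\dots$
\item Let $e$ enter tier $1$ of this bag. If all these bags are full, put $e$ in the pool.
\end{enumerate}
\textsc{Delete}$(e)$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Set $x\leftarrow\textsc{Leave}(e)$ and discard $e$.
\item If $e$ came from a bag $B(w,j)$ and $x$ is a $(j-1)$-head, call \textsc{Refill}$(w,j)$.
\end{enumerate}
\textsc{Refill}$(v,i)$: while $B(v,i)$ is not full and some item incident to $v$ has level above $i$,
\begin{enumerate}\setlength{\itemsep}{0pt}
\item \emph{Pull} the first such item $e$ in the order of names: set $x\leftarrow\textsc{Leave}(e)$, and let $e$ enter tier $1$ of $B(v,i)$.
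\item If $e$ came from a bag $B(w,j)$ and $x$ is a $(j-1)$-head, call \textsc{Refill}$(w,j)$.
\item If $x$ is an $i$-head, return.
\end{enumerate}
\end{minipage}}
\caption{The sampling process for one scale.}\label{fig:process}
\end{figure}

A \emph{step} is the placement of a new item, the \textsc{Leave} of a deleted item, or one pull, including any clearing that it causes. A \emph{moment} is a point between steps. Three properties follow directly from the description.
\begin{itemize}
\item[(P1)] The level of an item only decreases, so an item never returns to a bag. It makes at most $R$ entering reads per tier. In total it reads at most $\ell(\ell R+1)+1\le F$ entries, so its tape suffices.
\item[(P2)] Whenever an item leaves $B(w,j)$ reading a $(j-1)$-head, the step is immediately followed by a call to \textsc{Refill}$(w,j)$.
\item[(P3)] In \textsc{Refill}$(v,i)$ we have $j-1\ge i$, so every $(j-1)$-head is an $i$-head. Thus a call makes at most one further call, on a higher level, and returns right afterwards. So an update makes at most $\ell$ calls.
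\end{itemize}

A \emph{ghost} of $\tau$ is an item that has left the bag from $\tau$ since $\tau$ was last cleared (or since the start). Since that time there has been exactly one entering read at $\tau$ for each item of $X_\tau$ and each ghost, and exactly one leaving read for each ghost. The heads among these reads form $H^+_\tau$ and $H^-_\tau$, respectively.

\subsection{The good event}

Number all reads in the order in which they occur. We consider the following \emph{types} of reads:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] the entering reads at a given tier;
\item[(b)] the leaving reads from a given tier;
\item[(c)] the leaving reads from a given bag;
\item[(d)] the leaving reads of items that are being pulled into a given bag;
\item[(e)] all reads.
\end{enumerate}
Whether a read has a given type is known before its entry is seen. For a type and an interval of read numbers, let $N$ count the reads of this type in the interval, and let $Y_i$ count the $i$-heads among them. Let $\mathcal E$ be the event that, for all types, all intervals and all $0\le i\le\ell$,
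\begin{gather}
\tfrac12pN-20\ell\ \le\ Y_0\ \le\ \tfrac32pN+20\ell,\label{eq:coarse}\\
|Y_i-p_iN|\ \le\ \frac{p_iN}{8\ell}+80\ell^2.\label{eq:fine}
\end{gather}
These are at most $2^{3\ell}$ instances of Lemma~\ref{lm:chernoff}, with $z=10\ell$ and $\gamma\in\{1/2,1/(8\ell)\}$. Hence $\Pr[\mathcal E]\ge1-2^{-\ell}$.

\subsection{Properties of the bags}

\begin{lemma}\label{lm:bag}
Under $\mathcal E$, the process never halts, and at every moment each bag satisfies the following.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Its tiers have at most $\delta d/\ell$ ghosts in total.
\item It holds at most $9d$ items and contributes at most $14s$ edges to $H^+$.
\item If it is full, it holds at least $5d/2$ items.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|H^-_\tau|<k$ at every moment. By~\eqref{eq:coarse} for type (b), a tier has at most $2(k+20\ell)/p\le4k/p=\delta d/\ell^2$ ghosts. This proves part 1.

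Let the bag have $x$ items and $g\le d/10$ ghosts, and let it contribute $h$ edges to $H^+$. Summing~\eqref{eq:coarse} for type (a) over its tiers gives
\[
\tfrac12p(x+g)-s/400\ \le\ h\ \le\ \tfrac32p(x+g)+s/400.
\]
The number $x$ grows only when an item is added to a bag that is not full. Just after such a step we have $h\le4s$, so $x\le9d$. Hence $x\le9d$ at all moments, and the right inequality gives $h\le14s$. If $h\ge4s$, the right inequality gives $x\ge\frac23(4-\frac1{400})d-\frac d{10}\ge\frac52d$. This proves parts 2 and 3.

Finally, consider a tier $\tau$. Each promotion from $\tau$ is preceded, since the previous promotion or the start, by $kR=14s$ heads among the leaving reads from $\tau$. By~\eqref{eq:coarse}, at least $\frac23(14s-20\ell)/p\ge9d$ items left the bag from $\tau$ in this period. At most $9d$ items are promoted. So at most half of the items that ever arrive at $\tau$ are promoted from it. Fewer than $2^\ell$ items ever arrive at tier $1$, and therefore none is promoted from tier $\ell$.
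\end{proof}

\subsection{Emptying the pool}

\begin{lemma}\label{lm:refill}
Under $\mathcal E$, the following holds after every update. If $i\in[\ell]$ and $v$ is an endpoint of an item of level above $i$, then $B(v,i)$ holds at least $2d$ items.
\end{lemma}

\begin{proof}
Let $e$ be such an item. By (P1), its level has been above $i$ ever since its insertion. In particular, $B(v,i)$ was full just after $e$ was inserted. Let $t_0$ be the last moment at which $B(v,i)$ was full. The bag then held at least $5d/2$ items. Suppose that since $t_0$, exactly $N$ items have left the bag and $N'$ items have been pulled into it. It suffices to show that $N-N'\le d/2$.

By (P2), each of the $N$ departures that read an $(i-1)$-head caused its own call to \textsc{Refill}$(v,i)$. During such a call the bag was not full and $e$ was available. So the call can have ended only by pulling an item whose leaving read was an $i$-head. Thus the $N'$ pulls contain at least as many $i$-heads as the $N$ departures contain $(i-1)$-heads. With $\gamma=1/(8\ell)$, inequality~\eqref{eq:fine} for types (c) and (d) gives
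\[
(1+\gamma)p_iN'+80\ell^2\ \ge\ (1-\gamma)p_{i-1}N-80\ell^2.
\]
Now $p_{i-1}/p_i\ge1+1/(2\ell)\ge(1+\gamma)/(1-\gamma)$. Hence the right side is at least $(1+\gamma)p_iN-80\ell^2$, and
\[
N-N'\ \le\ 160\ell^2/p_i\ \le\ 320\ell^2d/s\ \le\ d/25.\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:pool}
Under $\mathcal E$, the pool is empty after every update that leaves $\rho^*(G)\le d$.
\end{lemma}

\begin{proof}
For $0\le i\le\ell$, let $Z_i$ be the set of endpoints of the items of level above $i$. For $i\ge1$, every $v\in Z_i$ has at least $2d$ items in $B(v,i)$. These items have level $i$, so both their endpoints lie in $Z_{i-1}$. As the bags are disjoint,
\[
2d|Z_i|\le e_G(Z_{i-1})\le d|Z_{i-1}|.
\]
It follows that $|Z_\ell|\le n2^{-\ell}<1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ideal}}

By Lemma~\ref{lm:bag}, each node owns at most $14s\ell$ edges of $H^+$. This gives $\rho^*(H^+)\le14s\ell$.

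The adversary influences when tiers are cleared, so we take a union bound over all possible clearing times. Fix a set $S$ of $\sigma\ge1$ nodes, a read number $b$, and a read number $a_\tau$ for each of the $\sigma\ell^2$ tiers $\tau$ owned by the nodes of $S$. Select a read if it is an entering read at one of these tiers $\tau$, its number lies in $[a_\tau,b]$, and its item has both endpoints in $S$. Whether a read is selected is known before its entry is seen. Define a second selection in the same way from the leaving reads.

For a given $\sigma$ there are at most $n^\sigma(2^{\ell/2})^{\sigma\ell^2+1}\le2^{\sigma\ell^3}$ choices of $S$, $b$ and $(a_\tau)$. Apply Lemma~\ref{lm:chernoff} with $\gamma=\eps$ and $z=4\sigma\ell^3$, and note that $z/\gamma=\eps s\sigma/20$. Summing over $\sigma$, we find that with probability at least $1-2^{-\ell}$, every such selection of $N$ reads with $Y$ heads satisfies
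\begin{equation}\label{eq:forall}
|Y/p-N|\le\eps N+\eps d\sigma/20.
\end{equation}

Assume this event and $\mathcal E$, and consider the end of any update and any $S$. Let $b$ be the number of the latest read, and let $a_\tau$ be the number of the first read after $\tau$ was last emptied. Let $x$ count the items in bags, and $g$ the ghosts, that have both endpoints in $S$. All of them belong to tiers owned by nodes of $S$, so $g\le\delta d\sigma$ by Lemma~\ref{lm:bag}. The first selection has $x+g$ reads and $e_{H^+}(S)$ heads. The second has $g$ reads and $e_{H^-}(S)$ heads. By~\eqref{eq:forall},
\begin{align*}
|\hat e(S)-(x+g)|&\le\eps(x+g)+\eps d\sigma/20,\\
|\tilde e(S)-x|&\le\eps x+2\eps g+\eps d\sigma/10\ \le\ \eps x+\eps d\sigma.
\end{align*}
Since $x\le e_G(S)$ and $\eps\le\delta\le1/10$, this gives~\eqref{eq:upper}. If $\rho^*(G)\le d$, then $x=e_G(S)$ by Lemma~\ref{lm:pool}, which gives~\eqref{eq:lower}.\qed

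\section{Small Space and Fast Worst-Case Updates}\label{sec:impl}

We first implement the process for graphs with $O(dn)$ edges, and then deal with the intervals in which the graph is denser.

\subsection{Sparse intervals}

Call an item \emph{active} if the unread part of its tape contains a head.

\begin{lemma}\label{lm:sim}
Consider an admissible stream in which the graph never has more than $3dn$ edges. With probability $1-O(2^{-\ell})$, the samples $H^+$ and $H^-$ can be maintained with $O(nsF)$ words and $\tO(1)$ worst-case update time. The implementation needs only the positions and values of the heads on each tape. Insertions and deletions of inactive items need not be reported to it.
\end{lemma}

\begin{proof}
An inactive item stays inactive and never reads a head. Inserting, moving or deleting it changes no sample and no counter, and does not affect which bags are full. It triggers no clearing and no call to \textsc{Refill}, and it does not make \textsc{Refill} return in line 3. So we may run the process on the active items alone, dropping each one when it becomes inactive. By induction over the steps, the samples, the counters and the locations of the active items are the same as in the full process.

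\paragraph{Data structures.} For each active item we store its name, its location, the number of entries it has read, and its unread heads. We keep the active items in balanced search trees ordered by name: one global tree, one for each tier, and one for each pair of an endpoint and a level. We also store the samples and the counters. Then each read, and each search for the next item to pull, costs $\tO(1)$ time.

\paragraph{Space complexity.} Condition on the history up to the end of a given update. The live items have at most $3dnF$ unread entries, and these are independent. By the Chernoff bound, at most $6nsF$ of them are heads, except with probability $e^{-nsF}$. During an update this number grows by at most $F$. Under $\mathcal E$, the samples and counters take $O(ns\ell)$ words.

\paragraph{Update time.} Assume $\mathcal E$, and consider one update of the full process. In a call to \textsc{Refill}$(v,i)$, only the last pull can read an $i$-head as its leaving read. By~\eqref{eq:fine} the call makes $O(\ell^2/p)$ pulls, and by~\eqref{eq:coarse} their leaving reads contain $O(\ell^2)$ heads. By (P3), the update therefore causes $O(\ell^3)$ clearings. Each of them makes at most $9d$ reads. So the update makes at most $W=O(\ell^3s/p)$ reads, and by~\eqref{eq:coarse} these contain $O(\ell^3s)$ heads.

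Apart from the item being inserted or deleted, each active item that the update touches either reads a head during the update or has an unread head at its end. Condition on the history up to the end of the update. If there were at most $W$ reads, the touched items have at most $WF$ unread entries. Except with probability $2^{-2\ell}$, only $O(pWF)=O(\ell^3sF)$ of these are heads. So the update touches $\tO(1)$ active items, each at most $F$ times. Emptying the samples of the cleared tiers also takes $\tO(1)$ time. A union bound over the updates completes the proof.
\end{proof}

\subsection{Dense intervals}

We now run $O(\log n)$ scales side by side, with independent randomness, on an arbitrary stream. Each scale is in one of three states, determined by the history of the edge count $m$.
\begin{itemize}
\item It is initially \emph{awake}, and it falls \emph{asleep} when $m$ reaches $3dn$. Let $G_0$ be the graph at that time.
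\item It stays asleep until $m$ drops to $2dn$. Let $G_1$ be the graph at that time.
\item It is then \emph{waking} for exactly $2n$ updates, after which it is awake again.
\end{itemize}
While the scale is waking, $|m-2dn|\le2n<dn$. Hence \emph{the scale is awake whenever $m\le dn$}.

\paragraph{The ideal algorithm.} A scale that is awake or waking passes each update to its process. A sleeping scale passes nothing. At the end of a sleep, it passes the deletions of $G_0\setminus G_1$ and then the insertions of $G_1\setminus G_0$, both in the order of names. All tapes are fully random. The answers are computed by a deterministic rule that looks only at the scales that are currently awake, and only at the changes made so far to their samples.

In this algorithm the process of an awake scale holds the current graph, and no process ever holds more than $3dn$ edges. The adversary learns about the tapes of a scale only through entries that have been read. So each process receives an admissible stream, and Theorem~\ref{th:ideal} and Lemma~\ref{lm:sim} apply to it.

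\begin{theorem}\label{th:impl}
The scales can be implemented with $O(nsF)$ words each, $\tO(n)$ preprocessing time and $\tO(1)$ worst-case update time, so that the following holds for every adaptive adversary. The implementation can be coupled with the ideal algorithm so that, with probability $1-O(2^{-\ell/2})$, both receive the same stream, and every awake scale has made the same sequence of changes to its samples in both.
\end{theorem}

\begin{proof}
An awake scale uses Lemma~\ref{lm:sim} and draws a fresh tape for each insertion.

\paragraph{Sleeping.} Let $n'\in[n,2n)$ be a power of two, and let $K=121sF$. Before a sleep begins, the scale has prepared an $\ell$-wise independent hash function $g$ from names to $n'$ buckets. For each bucket $b$ it has also prepared an empty sketch from Lemma~\ref{lm:recover} with sparsity $K$, and a $K$-wise independent hash function $h_b$ with range $[M]$. The coordinates of the sketch and the arguments of $h_b$ are the pairs $(e,f)$, where $e$ is a name and $f\in[F]$. All these functions are independent and have not been used before. Everything takes $O(nK)$ words.

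When $e$ is inserted or deleted during the sleep, let $b=g(e)$. For each $f\in[F]$ with $h_b(e,f)\le2\ell$, add $+1$ or $-1$, respectively, to coordinate $(e,f)$ of the sketch of $b$. If $e$ is the name of a stored item, also toggle a mark on this item. This takes $\tO(1)$ time, and the process itself stays frozen.

At the end of the sleep, the marked items are exactly the active items in $G_0\setminus G_1$. The nonzero coordinates of the vector sketched in bucket $b$ are the pairs $(e,f)$ with
\[
e\in G_0\triangle G_1,\qquad g(e)=b,\qquad h_b(e,f)\le2\ell.
\]
Such a coordinate equals $+1$ exactly when $e\in G_1$.

\paragraph{Waking.} Decode all the sketches. For each recovered coordinate $(e,f)$ with value $+1$, declare position $f$ on the tape of the new item $e$ to be a head, and draw its value uniformly from $[2\ell]$. All other positions are not heads. Pass to the process the deletions of the marked items, and then the insertions of the new items that have a head, both in the order of names. By Lemma~\ref{lm:sim}, the omitted updates have no effect. Finally, replace the hash functions and sketches by fresh ones.

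This takes $\tO(n)$ time and $O(nK)$ words. We spread the work over the first $n$ updates of the waking period. Updates that arrive while the scale is waking are put in a queue. During each of the last $n$ updates we pass two queued updates to the process, with fresh tapes. So the scale has caught up when it becomes awake.

\paragraph{Correctness.} The functions $g$ and $h_b$ influence no answer before the sleep ends, and the state of a scale depends only on the edge counts. So the whole history up to the end of the sleep is independent of these functions. Condition on that history, which fixes $G_0$ and $G_1$.

We have $|G_0\triangle G_1|\le5dn$. Let $X$ count the edges of this set in a given bucket. Then $\mathbb E\binom X\ell\le(5d)^\ell/\ell!$, and $\binom{10d+\ell}{\ell}\ge(10d)^\ell/\ell!$. By Markov's inequality, $X<10d+\ell\le11d$ except with probability $2^{-\ell}$.

Condition on a function $g$ for which this holds in all buckets. A bucket then has $N\le11dF$ relevant pairs, so $K\ge11pN$. By Lemma~\ref{lm:tv}, its sketch can be decoded except with probability $2^{-K}$. By the same lemma, its head positions are within distance $2^{-K}$ of independent ones. The functions $h_b$ are mutually independent. So we can couple the heads on the new tapes with those of the ideal algorithm, with failure probability $O(2^{-\ell})$ per bucket. Afterwards, the hash functions affect the answers only through these heads.

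We apply this coupling at the end of each sleep of each scale, in chronological order, and use identical tapes everywhere else. The total failure probability, including that of Lemma~\ref{lm:sim} in the ideal run, is $O(2^{-\ell/2})$. Outside this event the two runs agree and the resource bounds hold. The implementation gives up if it is about to exceed its time or space budget, so these bounds in fact hold always.
\end{proof}

\section{Wrapping Up: Proofs of Theorems~\ref{th:main} and~\ref{th:second}}\label{sec:wrap}

Let $d_0\in[s,2s)$ be the guess of the smallest scale. As in~\cite{SW}, we replace each edge by parallel copies, here $\mu=2d_0$ of them. This multiplies all densities by $\mu$ and turns one update into $\mu=\tO(1)$ updates. From now on $G$ is the resulting multigraph and $\rho^*=\rho^*(G)$. Estimates are divided by $\mu$ before they are reported. If $G$ has no edges, we report $0$ and an arbitrary node. Otherwise $d_0\le\rho^*\le d_0n$.

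We run the scales with $d=2^jd_0$ for $0\le j\le\lceil\log_2n\rceil$. At any time, one of them satisfies $\rho^*\le d\le2\rho^*$. We call it the \emph{right} scale. It is awake, because $m\le\rho^*n\le dn$.

By Theorem~\ref{th:impl}, it suffices to prove correctness for the ideal algorithm, and we may assume that the conclusion of Theorem~\ref{th:ideal} holds for all scales. The total failure probability is $O(2^{-\ell/2})$, which is at most $(nT)^{-c}$ if $C$ is large enough. The scales occupy $O(nsF\log n)$ words, that is, $O(n\ell^9/(\eps^2\delta))$ bits.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Here $\delta=\eps$. Each scale runs the algorithm of Lemma~\ref{lm:orient} on its multigraph $H^+$, with $D=14s\ell$. After each update of the process, we pass on the $\tO(1)$ net changes to $H^+$ in a fixed order, deletions first. The density bound $D$ then holds throughout. This adds $\tO(1)$ worst-case time and $O(ns\ell)$ words per scale.

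Let $\eta_d$ and $S_d$ be the number and the set maintained for the guess $d$. For each awake scale, define
\[
\nu_d=\frac{\eta_d/p-2\eps d}{1+\eps}.
\]
After every update we record the largest $\nu_d$ and a pointer to the corresponding set $S_d$. This gives the stated query times.

Since $\eta_d/p\le\hat e(S_d)/|S_d|$, inequality~\eqref{eq:upper} shows that $\nu_d\le\rho_G(S_d)$ for every awake scale. Now consider the right scale. Applying~\eqref{eq:lower} to a densest set gives $\rho^*(H^+)/p\ge(1-\eps)\rho^*-\eps d$. Using $\ell/\eps\le\eps s$ and $d\le2\rho^*$, we obtain
\[
\frac{\eta_d}p\ \ge\ \frac{(1-\eps)\rho^*-2\eps d}{1+\eps}\ \ge\ (1-6\eps)\rho^*,
\qquad\text{and so}\qquad
\nu_d\ \ge\ \frac{(1-10\eps)\rho^*}{1+\eps}\ \ge\ (1-11\eps)\rho^*.
\]
The theorem follows by running the algorithm with $1/\lceil22/\eps\rceil$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:second}]
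Here $\delta=1/10$. To answer a query, enumerate all awake scales and all nonempty sets $S\subseteq V$, and return the largest value of
\[
\frac{\tilde e(S)/|S|-\eps d}{1+\eps}
\]
together with its set $S$. This needs $O(n)$ additional words. By~\eqref{eq:upper}, each such value is at most $\rho_G(S)$. By~\eqref{eq:lower}, the value for the right scale and a densest set is at least $((1-\eps)\rho^*-2\eps d)/(1+\eps)\ge(1-6\eps)\rho^*$. We rescale $\eps$ as before.
\end{proof}

\section{Open problems}

We were not able to combine the space bound of Theorem~\ref{th:second} with the query time of Theorem~\ref{th:main}. The extra factor $1/\eps$ pays for resampling a tier after every loss of a small multiple of $\eps d$ edges. Theorem~\ref{th:second} avoids this cost by subtracting a sample of the ghosts, but the resulting graph has negative edges, and Lemma~\ref{lm:orient} does not apply to it. We also made no attempt to optimize the logarithmic factors.

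Our analysis lets the adversary see the samples of the awake scales, but it needs the unread coins and the hash functions to stay secret. Is there a deterministic algorithm with $\tO(n)$ space, when deletions are promised to concern existing edges? Finally, it would be interesting to extend Theorem~\ref{th:main} to directed graphs.

\end{document}
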